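\documentclass[11pt]{amsart}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2.5cm,a4paper]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\refi}{\mathrm{ref}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
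\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\title[Quantum Lefschetz property in all genera]{Quantum Lefschetz property for stable quasimap invariants in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be a smooth complete intersection. In {\em every genus $g$ and every degree $d>2g-2$}, with any number of marked points, we compare the virtual cycle of the moduli space of stable quasimaps to $X$ with the Euler class on the {\em reduced component} of the moduli space for $\PP^n$.

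Their difference is a sum over bipartite graphs. Vertices of one kind carry virtual cycles of $X$ of genus $<g$. Vertices of the other kind have some genus $h$ and degree at most $2h-2$, and carry classes from a finite list which does not depend on $d$. Neither degree bound can be improved uniformly in $X$. The formula holds for every stability parameter, so also for stable maps. It extends the genus $2$ theorem of Lee, Li and Oh.
\end{abstract}

\maketitle

\section*{Introduction}

Curve counting invariants of a complete intersection are hard to compute directly, while spaces of curves in $\PP^n$ have a torus action. A quantum Lefschetz formula passes from the former to the latter.

Let $X=\{f_1=\dots=f_m=0\}\subset\PP^n$ be a smooth complete intersection, with $\deg f_i=\ell_i$ and $m\geq0$. Fix a stability parameter $\varepsilon\in\mathbb{Q}_{>0}\cup\{0+,\infty\}$, and let $Q_{g,k,d}(X)\subset Q_{g,k,d}(\PP^n)$ be the moduli spaces of $\varepsilon$-stable quasimaps of genus $g$ and degree $d$ with $k$ marked points \cite{CKM}. The value $0+$ gives stable quasimaps and $\infty$ gives stable maps. If $L$ is the universal line bundle on the universal curve $\pi$, the first space is the zero locus of a section of
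$$
V_{g,k,d}\ :=\ \oplus_i\,\pi_*L^{\ell_i}
$$
on the second. In genus $0$ the virtual cycle is the refined Euler class of this section \cite{KKP}.

In higher genus $Q_{g,k,d}(\PP^n)$ is usually reducible and $V_{g,k,d}$ is not a bundle. For $d>2g-2$, the {\em reduced component} $Q^{\red}_{g,k,d}(\PP^n)$ is the closure of the locus of smooth domains, or equivalently of the locus where $R^1\pi_*L=0$. On any proper birational model of it on which the ideals $\Fitt_0R^1\pi_*L^{\ell_i}$ are invertible, $\oplus_i\pi_*L^{\ell_i}$ is a bundle. Its refined Euler class pushes down to the {\em reduced cycle}
$$
e^{\refi}(V_{g,k,d})\cap[Q^{\red}_{g,k,d}(\PP^n)]\ \in\ A_*(Q_{g,k,d}(X)),
$$
which does not depend on the model. This construction is due to Vakil--Zinger \cite{VZ} in genus $1$ and to Hu--Li \cite{HL} in general. It was reworked and extended to quasimaps by Cobos Rabano--Mann--Manolache--Picciotto \cite{CMMP}.

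The problem is to compare the reduced cycle with the virtual one. In genus $1$ this was done in \cite{LZ,Zi,CL,LO} for stable maps and in \cite{LiM} for quasimaps. The closest work to ours is that of Lee, Li and Oh \cite{LLO}, who treat $g=2$, $k=0$, $d\geq3$ and $\varepsilon=0+$. Comparisons in all genera are conjectured for threefolds in \cite{HL,CMMP}. There are also other invariants which discard contracted components \cite{ES,Ne,Xu}, and other higher genus formulae based on twisted invariants of $\PP^n$ \cite{FL,GJR}. These do not involve the reduced component.

\smallskip
We prove a comparison for all $g$, $k$, $\varepsilon$ and $d>2g-2$. For a Calabi--Yau $3$-fold, write $N_{g,d}$ and $N^{\red}_{g,d}$ for the degrees of the virtual and reduced cycles with $k=0$.

\begin{Thm}\label{CY}
Let $X$ be a Calabi--Yau $3$-fold and $g\geq1$. Then
$$
\sum_{d>2g-2}\big(N_{g,d}-N_{g,d}^{\red}\big)\,q^d
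$$
is a polynomial in $q$ and finitely many generating series of descendant invariants of $X$ of genus $<g$. For stable maps, it is a polynomial in $q$ and finitely many of the series $\sum_{d>0}d^aN_{h,d}\,q^d$ with $h<g$, $a\geq0$.
\end{Thm}

This comes from an identity of cycles which holds for every $X$. A {\em graph} of type $(g,k,d)$ is a connected graph $\Gamma$ with $k$ legs whose vertices are black or white, every edge joining a black vertex to a white one. Each vertex has a genus $g_v$ and a degree $d_v$, with $\sum g_v+b_1(\Gamma)=g$ and $\sum d_v=d$. It determines a moduli space $Q_v(X)$, with one marked point for each leg and edge at $v$. Graphs with an unstable vertex are omitted. Let $\Delta^!$ be the Gysin map which matches the two evaluations at each edge, and let $\iota_\Gamma$ be the gluing morphism to $Q_{g,k,d}(X)$.

Suppose we are given polynomials
$$
\Theta^r_{h,k,e}\ \in\ A_*(Q_{h,k+r,e}(X))[z_1,\dots,z_r].
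$$
For a black vertex $v$ of genus $h$ and degree $e$ with $k$ legs and $r$ edges, let $\Theta_v$ be this polynomial with $z_i$ replaced by the cotangent line class at the {\em white} end of the $i$-th edge. Put
$$
\Gamma(\Theta)\ :=\ \frac1{|\Aut\Gamma|}\ \iota_{\Gamma*}\,\Delta^!\Big(\prod_{v\text{ black}}\Theta_v\times\prod_{v\text{ white}}[Q_v(X)]^{\vir}\Big).
$$

\begin{Thm}\label{main}
There are polynomials $\Theta^r_{h,k,e}$, for $r\geq1$ and $0\leq e\leq2h-2$, such that for all $g$, $k$ and $d>2g-2$,
\begin{equation}\label{qlp}
[Q_{g,k,d}(X)]^{\vir}\ =\ e^{\refi}(V_{g,k,d})\cap[Q^{\red}_{g,k,d}(\PP^n)]\ -\ \sum_\Gamma\Gamma(\Theta)
\end{equation}
in $A_*(Q_{g,k,d}(X))$. The sum is over graphs of type $(g,k,d)$ which have a black vertex and satisfy
$$
d_v\ \leq\ 2g_v-2\qquad\text{at every black vertex.}
$$
Moreover $\Theta^r_{h,k,e}=0$ if $r>(n+1)h+\sum_i(\ell_ie+1-h)$.
\end{Thm}

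Black vertices have positive genus, so the white vertices have total genus $<g$. For fixed $g$ and $k$, a finite list of polynomials serves for all $d$. They are given by the closed formula \eqref{closed} in terms of blowups of explicit ideals. Corollary \ref{inverse} inverts \eqref{qlp}, writing every virtual cycle through reduced cycles and vertices of degree $\leq2h-2$.

For $g=2$, $k=0$ and $\varepsilon=0+$ there are three graphs. They are the three boundary loci of \cite{LLO}, and we evaluate them in Section \ref{genus2}. All their black vertices have degree $0$. From genus $3$ on, subcurves of positive degree with a special line bundle are unavoidable.

\begin{Thm}\label{sharp}
The two degree bounds in Theorem \ref{main} are optimal in the following sense.
\begin{enumerate}
\item Let $g\geq2$, $d=2g-2$ and $X=\PP^{g-1}$. The virtual cycle and the closure of the locus $R^1\pi_*L=0$ do not differ by a class supported on singular domains.
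\item Let $1\leq h<g$, $d>2g-2$ and $X=\PP^h$. The graphs with a black vertex of genus $h$ and degree $2h-2$ cannot be omitted from \eqref{qlp}, whatever classes are put on the remaining graphs.
\end{enumerate}
\end{Thm}

For $h\geq2$ we do not reduce $\Theta^r_{h,k,e}$ to Chern classes of tautological bundles. In particular, we do not assert that the polynomial in Theorem \ref{CY} is linear with constant coefficients, as proposed in \cite{HL}.

\subsection*{Notation}
We work over $\CC$. Chow groups have rational coefficients; we use \cite{Kr} for Artin stacks and \cite{Ma} for virtual pullbacks. We write $G(-)$ for the Grothendieck group of coherent sheaves. The Chow and Grothendieck groups of a derived stack are those of its truncation. Operations on complexes, algebras of complexes and derived stacks, including limits and colimits, are derived. A complex is {\em coherent} if it has bounded coherent cohomology. Statements about a stack which is not quasi-compact are meant on each quasi-compact open substack.

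A subcurve is a union of irreducible components. We write $\LL_i$ for the cotangent line at a marked point, $\psi_i=c_1(\LL_i)$, and $J:=\{1,\ell_1,\dots,\ell_m\}$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Stable quasimaps, colourings and the plan}

\subsection*{Stable quasimaps}
Let $L$ be a line bundle on a prestable marked curve $C$. The {\em weight} of a subcurve $Y$ is
$$
w(Y)\ :=\ \deg\big(\omega_C^{\log}\otimes L^{3}\big)|_Y .
$$
Let $\fM=\fM_{g,k,d}$ be the stack of pairs $(C,L)$ for which every component has nonnegative degree and weight. It is smooth and irreducible, and smooth curves are dense in it. The type $(1,0,0)$ will never occur. On the open substack $\fM^{\st}$ where every component has positive weight, $\omega^{\log}\otimes L^3$ is ample. So $\fM^{\st}$ is the quotient of a smooth quasi-projective variety by a linearised action of a linear group.

Let $E$ be a complex which is locally a map of bundles $[A\to B]$ in degrees $0,1$. Then $\VV(E):=\Spec\Sym E^\vee$ is locally the derived kernel of this map. Let $R=\oplus_{j\geq0}R_j$ be a graded commutative algebra of complexes, with $R_j$ of this form for $j\in J$. We put
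\begin{equation}\label{XR}
\XX(R)\ :=\ \text{the fibre over $0$ of }\ (f_1,\dots,f_m):\VV(R_1^{\oplus n+1})\longrightarrow\VV(\oplus_iR_{\ell_i}).
\end{equation}
This is functorial in $R$ and commutes with base change.

For $R=\oplus_jR\pi_*L^j$ on $\fM$, it parametrises sections $u$ of $L^{\oplus n+1}$ with $f_i(u)=0$. Let $\cQ\subset\XX(R)$ be the open substack of quasimaps: the zeros of $u$ are finite and avoid nodes and marked points. The morphism $\cQ\to\fM$ is quasi-smooth of relative virtual dimension
$$
\chi\ :=\ (n+1)(d+1-g)-\textstyle\sum_i(\ell_id+1-g),
$$
and gives the obstruction theory of \cite{CKM}. We write $\cQ_S$ for its base change to $S$. For every $\varepsilon$, the space $Q_{g,k,d}(X)$ is open in the truncation of $\cQ_{\fM^{\st}}$. We do not impose $\varepsilon$-stability until Section \ref{proofmain}.

\subsection*{Colourings}
A finite set of sections of the smooth locus of a family $C\to S$ colours the components of each geometric fibre: a component is {\em white} if it meets one of the sections, and {\em black} otherwise. A {\em colouring} is an assignment of colours which is \'etale locally of this form. We denote it by its black part $Z$. So $Z=\emptyset$ is all white, $Z=C$ is all black, and smoothing a node with a white branch produces a white component.

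Two sections lie on the same component over an open subset of $S$. Hence colourings form an \'etale sheaf of posets, whose stalk at $s$ is the set of subcurves of $C_s$. Locally it is represented by finitely many copies of $S$ glued along open subsets. Let $\fS\to\fM$ be the \'etale, non-separated stack of triples $(C,L,Z)$ such that
\begin{itemize}
\item[-] every black component has positive weight, and
\item[-] there is a white component, or $d>2g-2$.
\end{itemize}
This is a variant of Costello's stack of weighted curves \cite{Co}, as used in \cite{BS}.

\subsection*{Plan of the proof of Theorem \ref{main}}
In Section \ref{local} we study the part of $R^1\pi_*L^j$ carried by the black subcurve. In Section \ref{cycles} we remove it from the obstructions. This gives a cycle $\Omega$ on $\cQ_\fS$, which is the virtual cycle on white curves and the reduced cycle on black ones. In Section \ref{decomp} we write $\Omega$ as a sum over subcurves of $Z$, by inclusion--exclusion. The Key Lemma kills the term of any subcurve with a connected component of genus $h$ and degree $>2h-2$. In Section \ref{lower} we show that each remaining term is a product.

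Several ideas are borrowed. Blowing up Fitting ideals comes from \cite{HL}, and doing so on the stack of line bundles from \cite{CMMP}. The spaces of Section \ref{cycles} play the role of spaces of maps from curves with a contracted subcurve, as in \cite{RSW,BCM,BC}. Inclusion--exclusion was used in a similar way for Hilbert schemes of points in \cite{Li,Re}. The Key Lemma uses the slope inequality familiar from specialisation of divisors to graphs \cite{Ba}. The truncation in \eqref{Xi} is modelled on quasimap wall-crossing \cite{CK,Zh}.

\section{Local structure of the first cohomology}\label{local}

\subsection{The part carried by a subcurve}
Let $(C,L)$ be a family over an affine noetherian scheme $S$, and let $D$ be a sum of sections defining the colouring $Z$. For $j\geq1$ put
$$
T^Z_j\ :=\ H^1(C\smallsetminus D,\,L^j)\ =\ \varinjlim_a H^1(C,L^j(aD)).
$$
This is a quotient of $H^1(C,L^j)$, and it commutes with arbitrary base change. We have $T^\emptyset_j=0$ and $T_j^C=H^1(C,L^j)$.

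\begin{lemm}\label{dual}
Let $S=\Spec\Lambda$ be local with residue field $\CC$, and let $I$ be the injective hull of $\CC$. Then $\Hom(T^Z_j,I)$ is the module of sections of $\omega_{C/S}\otimes L^{-j}\otimes_\Lambda I$ supported on the black part of the closed fibre. The support of any section of this sheaf is a subcurve of the closed fibre.
\end{lemm}

\begin{proof}
A section lies in $\omega\otimes L^{-j}\otimes I'$ for some $I'\subset I$ of finite length. This sheaf is an iterated extension of line bundles on the closed fibre, so it has no embedded points. This proves the last claim. By Serre duality,
$$
\Hom(T_j^Z,I)\ =\ \textstyle\bigcap_aH^0\big(\omega\otimes L^{-j}(-aD)\otimes I\big).
$$
By Krull's intersection theorem, these are the sections which vanish near $D$. Such a section is one whose support contains no white component.
\end{proof}

So the quotient $T_j^Z$ does not depend on $D$, and defines a coherent sheaf for any coloured family. For $Z'\subset Z$ there is a surjection $T^Z_j\to T^{Z'}_j$. On $\fS$, the sheaves $T_j^Z$ vanish over the locus of smooth curves.

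\subsection{Key Lemma}
The bound $2h-2$ comes from the following statement.

\begin{lemm}\label{key}
Let $(C,L)$ be an object of $\fM$ over $\CC[[t]]$ with smooth generic fibre. Let $Y$ be a subcurve of the closed fibre, having a connected component $Y_0$ of genus $h$ with $\deg L|_{Y_0}>2h-2$. Then there is an irreducible component $v\subset Y_0$ such that
$$
T_j^{Y'\cup v}\longrightarrow T_j^{Y'}
$$
is an isomorphism for all subcurves $Y'\subset Y$ and all $j\geq1$.
\end{lemm}

\begin{proof}
Here $I=\CC((t))/\CC[[t]]$. Consider the sections $\eta$ of $\omega\otimes L^{-j}\otimes I$ supported on $Y$, for all $j\geq1$. By Lemma \ref{dual}, it suffices to find $v\subset Y_0$ contained in the support of none of them.

Suppose there is no such $v$, and choose finitely many sections whose supports cover $Y_0$. Let $\phi_\eta(v)\geq0$ be the order of the pole of $\eta$ in $t$ at the generic point of $v$. Let $\phi$ be the maximum of the $\phi_\eta$ over the chosen sections. Then $\phi>0$ on $Y_0$, and $\phi=0$ on the other components which meet $Y_0$.

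Fix $v\subset Y_0$ and a chosen $\eta$ with $\phi_\eta(v)=\phi(v)$. The leading coefficient of $\eta$ along $v$ is a nonzero rational section of $\omega\otimes L^{-j}$ on the normalisation of $v$, regular away from the nodes. Consider a node $xy=t^c$, where $x$ is the coordinate on a branch of $v$ and the other branch lies on $v'$. Let $o$ be the order of the leading coefficient at this branch. Expand a local lift of $\eta$ as $\sum_{i\in\mathbb Z}a_i(t)x^i$. Its valuations along $v$ and $v'$ are $\min_i\mathrm{val}(a_i)$ and $\min_i(\mathrm{val}(a_i)+ci)$. Since $\mathrm{val}(a_o)=-\phi(v)$, we get $\phi(v')\geq\phi_\eta(v')\geq\phi(v)-co$. That is,
\begin{equation}\label{slope}
o\ \geq\ \big(\phi(v)-\phi(v')\big)/c .
\end{equation}
As $\deg L|_v\geq0$, we also have
$$
\deg(\omega\otimes L^{-1})|_v\ \geq\ \deg(\omega\otimes L^{-j})|_v\ \geq\ \sum_{\text{branches on }v}o .
$$
Sum this over $v\subset Y_0$. By \eqref{slope}, the two branches at a node of $Y_0$ together contribute at least $0$. Each of the $r$ nodes joining $Y_0$ to the rest of the curve contributes a positive integer. Hence $2h-2+r-\deg L|_{Y_0}\geq r$, a contradiction.
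\end{proof}

\subsection{Base change}\label{base}
Call a coloured family {\em good} if the ideals $\Fitt_0T_j^Z$, $j\in J$, are invertible. Write locally $R\pi_*L^j=[A_j\to B_j]$ and put
$$
B_j^Z\ :=\ \ker(B_j\to T_j^Z).
$$
For a good family, $B^Z_j$ is a bundle of the same rank as $B_j$, and it commutes with pullback to other good families. Indeed, it is the image of a presentation matrix of $T^Z_j$. Locally one maximal minor generates the Fitting ideal, and by Cramer's rule its columns are a basis of the image. When $Z=C$, the map $A_j\to B_j^Z$ is onto. Then $\pi_*L^j$ is a bundle commuting with such pullbacks, which is why the reduced cycle is well defined.

We use two modifications. The first is the blowup $\widehat\fS\to\fS$ of $F:=\prod_{j\in J}\Fitt_0T^Z_j$. It is good.

The second serves all colourings at once. Locally on $\fM$, finitely many colourings exhaust all stalks. Discard $Z=C$ if $d\leq2g-2$, and blow up the product of the Fitting ideals of the others. These local blowups glue by their universal property. Functorial resolution of singularities \cite{Te} then gives a proper representable birational morphism
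$$
\widetilde\fM\longrightarrow\fM
$$
from a smooth stack, over which every local colouring in $\fS$ is good. It is invariant under relabelling the marked points.

The first blowup is unaffected by the white part of the curve.

\begin{lemm}\label{transverse}
Let $\iota:\fS'\to\fS$ be the stack of coloured curves with $a$ chosen nodes, all of whose branches are white. Then $\widehat\fS':=\widehat\fS\times_\fS\fS'$ is the blowup of $\fS'$ along $F$, and $\iota^![\widehat\fS]=[\widehat\fS']$.
\end{lemm}

\begin{proof}
Fix a point of $\fS'$. Let $\Lambda'$ be the base of a miniversal formal deformation of $(C,L)$ which preserves the chosen nodes, and put $\Lambda=\Lambda'[[s_1,\dots,s_a]]$. We extend the deformation to $\Lambda$. On the complement $C^\circ$ of the chosen nodes, take the pullback from $\Lambda'$. On an affine neighbourhood of the $i$-th node, take a smoothing with parameter $s_i$. These glue, because deformations of a smooth affine curve with a line bundle are trivial. The result is versal.

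The black subcurve lies in $C^\circ$. By Lemma \ref{dual}, the module $T_j^Z$ over any Artin quotient of $\Lambda$ depends only on the family $C^\circ$ with its line bundle. So it is isomorphic to the pullback of the module over $\Lambda'$. Thus $F_\Lambda=F_{\Lambda'}\Lambda$, and the Rees algebra of $F_\Lambda$ is the flat base change of that of $F_{\Lambda'}$. In it, $s_1,\dots,s_a$ is a regular sequence, and the quotient is the Rees algebra of $F_{\Lambda'}$.
\end{proof}

\section{Derived spaces and virtual cycles}\label{cycles}

\subsection{Removing the black obstructions}
Let $S$ be affine, $D$ a sum of sections of the smooth locus, and $U=C\smallsetminus D$. Writing $L^\bullet=\oplus_{j\geq0}L^j$, form the fibre product of graded algebras
\begin{equation}\label{RD}
R^D\ :=\ R\Gamma(C,L^\bullet)\times_{R\Gamma(U,L^\bullet)}H^0(U,L^\bullet).
\end{equation}
If $D$ defines $Z$, then $R^D_j$ is the fibre of $R\Gamma(C,L^j)\to T_j^Z[-1]$. So locally
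\begin{equation}\label{ABZ}
R_j^D\ \cong\ [A_j\longrightarrow B_j^Z].
\end{equation}
Enlarging $D$ gives a map of algebras, which is a quasi-isomorphism if the colouring does not change. Define $R^Z$ by taking the filtered colimit over all finite sets of sections through white components, and sheafifying. It is locally equal to some $R^D$. It is functorial in $S$ and contravariant in $Z$, and $R^\emptyset=\oplus_jR\pi_*L^j$.

For a good family, \eqref{XR} applies to $R^Z$. Let $\cQ^Z\subset\XX(R^Z)$ be the preimage of $\cQ_S\subset\XX(R^\emptyset)$. By \eqref{ABZ}, it commutes with pullback between good families, and $\cQ^Z\to\cQ_S$ is a closed embedding. For good colourings $Z'\subset Z$ we have a morphism $\cQ^Z\to\cQ^{Z'}$. It is an equivalence where $B_j^Z=B_j^{Z'}$ for all $j\in J$.

\begin{lemm}\label{qs}
The morphism $\cQ^Z\to S$ is quasi-smooth of relative virtual dimension $\chi$.
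\end{lemm}

\begin{proof}
The relative tangent complex at a point $u$ over $s$ is the fibre of
$$
df(u):(R_1^Z|_s)^{\oplus n+1}\longrightarrow\oplus_iR^Z_{\ell_i}|_s .
$$
It has rank $\chi$. We must show that $df(u)$ is onto on $H^1$. Choose $D$ to avoid the base points of $u$. By \eqref{RD}, the fibre of $R^D\to H^0(U,L^\bullet)$ is $\cP[-1]$, where $\cP=H^0(L^\bullet(\infty D)/L^\bullet)$ is the module of polar parts. The algebra $R^D$ acts on it through $R\Gamma(C,L^\bullet)$. The derived restriction of $H^0(U,L^\bullet)$ to $s$ has no $H^1$, so $\cP|_s\to H^1(R^D|_s)$ is a surjection of modules. Since $X$ is smooth, $df(u):L^{\oplus n+1}\to\oplus_iL^{\ell_i}$ is onto near $D$. Hence it is onto on polar parts, and so on $H^1$.
\end{proof}

\subsection{Virtual cycles}

\begin{defi}
The cycle $\Omega\in A_*(\cQ_\fS)$ is obtained by forming $\cQ^Z$ over $\widehat\fS$, taking the virtual pullback of $[\widehat\fS]$ to it, and pushing forward.
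\end{defi}

Virtual pullback commutes with projective pushforward, so we may replace $\widehat\fS$ by any projective birational model of it.

From now on, a {\em family} is a morphism $S\to\fS$ with $S$ smooth and quasi-projective. Then $\cQ_S$ is quasi-projective. Let $\Omega(S)\in A_*(\cQ_S)$ be the Gysin pullback of $\Omega$.

Suppose $C\to S$ is glued from curves $C_v\to S$ along pairs of marked points. At each such node, $u$ takes values in a bundle of punctured affine cones over $X$, which is smooth over $S$. Given cycles $\alpha_v$ on the spaces $\cQ_S$ of the $C_v$, apply to their product the Gysin maps of the diagonal of $S$ and of the diagonals of these bundles. We denote the result by $\boxtimes_v\alpha_v\in A_*(\cQ_S)$. This operation is associative and commutes with Gysin pullback in $S$. On moduli spaces it is the map $\Delta^!$ of the Introduction, since the identification of the two fibres of $L$ at a node is determined by $u$.

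\begin{prop}\label{Omega}
\begin{enumerate}
\item Where $Z=\emptyset$, the cycle $\Omega$ is the virtual cycle.
\item Where $Z=C$, its restriction to $Q_{g,k,d}(X)$ is the reduced cycle.
\item If $C$ is glued from coloured curves $C_v$ along points which lie on white components in every fibre, then $\Omega(S)=\boxtimes_v\Omega_v(S)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is immediate. In (2), $R_j^Z$ is the bundle $\pi_*L^j$ for $j\in J$. So $\cQ^Z$ is the derived zero locus of the section $f(u)$ of $V$ on an open subset of the bundle $(\pi_*L)^{\oplus n+1}$ over $\widehat\fS$. The $\varepsilon$-stable part of this bundle is integral if nonempty. It is proper over $Q_{g,k,d}(\PP^n)$ and isomorphic to it over smooth domains. Hence it is a model of the reduced component.

For (3), Lemma \ref{dual} shows that $T_j^Z\to\oplus_vT_j^{Z_v}$ is an isomorphism. Therefore the normalisation sequence
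$$
0\to H^0(U,L^\bullet)\to\oplus_vH^0(U_v,L^\bullet)\to\oplus_{\text{glued nodes }\nu}\,L^\bullet|_\nu\to0
$$
is exact. So all three terms on the right of \eqref{RD}, and hence $R^Z$, are obtained from those of the $C_v$ by equalising the values at the nodes. Over a good base, $\cQ^Z$ is thus the fibre product of the $\cQ^{Z_v}$ over the diagonals used to define $\boxtimes$.

The stack $\fS'$ of such glued curves is smooth over $\prod_v\fS_v$, and $F=\prod_vF_v$ on it. Hence $\widehat\fS'$ is the pullback of $\prod_v\widehat\fS_v$. Now (3) follows from Lemma \ref{transverse} and functoriality of virtual pullbacks.
\end{proof}

\section{Decomposition of the cycle}\label{decomp}

We first decompose structure sheaves, because the vanishing of a sheaf can be checked locally. Riemann--Roch then takes us back to cycles.

\subsection{Inclusion--exclusion for sheaves}
Let $\fS_{\leq i}\subset\fS$ be the open substack where $w(Z)\leq i$. Let $\fS_i$ be its reduced closed substack where $w(Z)=i$. Locally $\fS_i$ is the locus where the nodes joining black to white persist. So it is smooth. We denote its normal bundle by $\cN$.

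Let $\fR_{\leq i}$ parametrise a point $(C,L,Z)$ of $\fS$ with a second colouring $Z'\subset Z$ of weight $\leq i$. Remembering $Z$ or $Z'$ gives \'etale maps
$$
\mathsf p:\fR_{\leq i}\to\fS,\qquad\mathsf q:\fR_{\leq i}\to\fS_{\leq i}.
$$
We use the same letters for their base changes to $\cQ$. The stack $\fR_i:=\mathsf q^{-1}(\fS_i)$ is finite over $\fS$. Indeed, \'etale locally near $(C,L,Z)$ it is a disjoint union over the subcurves $Y\subset Z$ of weight $i$. The piece indexed by $Y$ is the closed locus where the nodes joining $Y$ to its complement persist.

For a local colouring $Z$, form $\cQ^Z$ over $\widetilde\fM$. Let $\cF^Z$ be the pushforward of its structure sheaf to $\cQ$. It is coherent by Lemma \ref{qs}, and covariant in $Z$. The universal colouring gives a complex $\cF$ on $\cQ_\fS$.

A proper birational morphism of smooth stacks pushes $\cO$ forward to $\cO$. By base change, $\cF^\emptyset=\cO_\cQ$. For the same reason, $\cF$ can be computed on any smooth good proper birational model of $\fS$, as any two are dominated by a third.

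On $\cQ_\fS$ define
$$
\cF_i\ :=\ \colim_{Z'\subset Z,\ w(Z')\leq i}\cF^{Z'} .
$$
The index is an \'etale sheaf of posets. The colimit is taken on the \'etale site of each smooth chart, sectionwise, and then sheafified. Its stalk at a geometric point is the colimit of the stalks of $\cF^Y$ over the subcurves $Y\subset Z$ of weight $\leq i$. So the construction is compatible with change of chart.

We have $\cF_{-1}=0$. Over $\fS_{\leq i}$ we have $\cF_i=\cF$, because the index has a final object there. Put
$$
\cG_i\ :=\ \Cone(\cF_{i-1}\to\cF)\quad\text{over }\fS_{\leq i}.
$$
It vanishes over $\fS_{\leq i-1}$, so it is supported over $\fS_i$.

\begin{prop}\label{sheaves}
The complexes $\cG_i$ are coherent, so they have classes in $G(\cQ_{\fS_i})$. In $G(\cQ_\fS)$,
\begin{equation}\label{Gdec}
[\cF]\ =\ \textstyle\sum_i\mathsf p_*\mathsf q^*[\cG_i].
\end{equation}
Moreover $\cG_i$ vanishes wherever $Z$ has a connected component of genus $h$ and degree $>2h-2$.
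\end{prop}

\begin{proof}
Black components have positive weight. So the subcurves of weight $i$ are maximal among those of weight $\leq i$. The stalk of $\Cone(\cF_{i-1}\to\cF_i)$ is therefore the stalk of
\begin{equation}\label{cube}
\bigoplus_{Y\subset Z,\ w(Y)=i}\Cone\Big(\colim_{Y'\subsetneq Y}\cF^{Y'}\longrightarrow\cF^Y\Big).
\end{equation}
The summand indexed by $Y$ is the stalk of $\cG_i$ at the colouring $Y$. Inclusion of the index posets gives maps $\mathsf q^*\cF_a\to\mathsf p^*\cF_a$ for all $a$. By adjunction we get
$$
\mathsf p_!\,\mathsf q^*\cG_i\longrightarrow\Cone(\cF_{i-1}\to\cF_i),
$$
and \eqref{cube} says that this is an equivalence on stalks. The support of $\mathsf q^*\cG_i$ is finite over $\cQ_\fS$, so $\mathsf p_!$ acts on it as a finite pushforward. Hence if $\cF_{i-1}$ is coherent, so are $\cG_i$ and $\cF_i$. This proves coherence by induction. Since $\cF_i=\cF$ for large $i$, it also proves \eqref{Gdec}.

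For the last claim, let $(C,L,Y)$ be a point of $\fS_i$ where $Y$ has such a component. By \eqref{cube}, the stalks of $\cG_i$ there are those of the total cofibre of the cube $(\cF^{Y'})_{Y'\subset Y}$. This is the pushforward of the total cofibre of the cube $(\cO_{\cQ^{Y'}})_{Y'\subset Y}$. By properness, it is enough to show that the latter vanishes near each point $s\in\widetilde\fM$ above $(C,L)$.

Choose a formal arc through $s$ whose generic curve is smooth. All colourings $Y'\subset Y$ are good on it. Let $v$ be the component given by Lemma \ref{key}. For $j\in J$, the map $B_j^{Y'\cup v}\to B_j^{Y'}$ of bundles of equal rank is an isomorphism on the arc, hence near $s$. So every edge of the cube in the direction $v$ is an equivalence near $s$, and the total cofibre vanishes.
\end{proof}

\subsection{From sheaves to cycles}
Let $\tau:G(-)\to A_*(-)$ be the Riemann--Roch map for quasi-projective schemes. We use three standard facts.
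\begin{enumerate}
\item[(a)] It commutes with proper pushforward \cite[Theorem 18.2]{Fu}.
\item[(b)] For schemes over a smooth base $S$, the map $\tau^S:=\td(T_S)^{-1}\cap\tau$ commutes with Gysin pullback along morphisms $S'\to S$ of smooth bases \cite[Theorem 18.2, Example 18.3.12]{Fu}.
\item[(c)] For a quasi-smooth quasi-projective derived scheme $Y$, we have $\tau(\cO_Y)=\td(T_Y^{\vir})\cap[Y]^{\vir}$. This is \cite[Theorem 4.2.3]{CKap}, applied to a presentation of $Y$ as a dg-manifold.
\end{enumerate}
For a family $S$, let $\cF_S$ be the pullback of $\cF$. Compute $\cF$ on a projective resolution of $\widehat\fS$. Base change, (a) and (c) then show that
\begin{equation}\label{RR}
\Omega(S)\ \text{ is the part of $\tau^S(\cF_S)$ of dimension }\dim S+\chi .
\end{equation}

Call a family {\em split} if it maps to some $\fS_i$. Its curve is then the union of a black family and a white family, glued along nodes. Let $\cG_S\in G(\cQ_S)$ be the Gysin pullback of $[\cG_i]$ along $S\to\fS_i$. Define
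$$
\gamma(S)\ :=\ \text{the part of $\td(\cN)^{-1}\cap\tau^S(\cG_S)$ of dimension }\dim S+\chi+\rank\cN .
$$
By (b), $\gamma$ commutes with Gysin pullback between split families. For $i=0$ it is the virtual cycle.

Call a family {\em transverse} if, at each point, the smoothing parameters of the nodes with a black branch have independent differentials. Call a split family {\em general} if this holds for the nodes with two black branches. If $S$ is transverse, then $S_i:=S\times_\fS\fR_i$, coloured by $Z'$, is a general split family. The map $\kappa_i:S_i\to S$ is finite and unramified with normal bundle $\cN$.

Pull \eqref{Gdec} back to such an $S$ and apply (a) and \eqref{RR}. We obtain the following.

\begin{coro}\label{cycledec}
For every transverse family,
\begin{equation}\label{Adec}
\Omega(S)\ =\ \textstyle\sum_i\kappa_{i*}\gamma(S_i).
\end{equation}
The cycle $\gamma$ vanishes on a split family with a black connected component of genus $h$ and degree $>2h-2$.
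\end{coro}

\section{Lower genus contributions}\label{lower}

\subsection{The black vertices}\label{vertices}
For a line bundle $M$ on $S$, the {\em bubble} of $M$ is the curve $\PP(\cO\oplus M)$ with its two sections $0$ and $\infty$, labelled so that the cotangent line at $0$ is $M$. Inserting a bubble at a node or a marked point, and pulling back $L$, does not change $\cQ_S$.

Let $r\geq1$. Take $S\to\fM^{\st}_{h,k+r,e}$ and line bundles $M_1,\dots,M_r$ on $S$. Colour the curve black. Attach the point $0$ of a white bubble of $M_i$ to the $(k+i)$-th marked point, and move that marked point to $\infty$. This is a split family, so it has a cycle $\gamma$.

These cycles commute with Gysin pullback. Their values on the finite dimensional approximations \cite{EG} of the quotient stack $\fM^{\st}_{h,k+r,e}\times B\GG_m^r$ define a polynomial
$$
\Theta^r_{h,k,e}\ \in\ A_*\big(\cQ_{\fM^{\st}_{h,k+r,e}}\big)[z_1,\dots,z_r],\qquad z_i=c_1(M_i).
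$$
It pulls back to $\gamma$ for every $S$ as above. Indeed, $S$ maps to an approximation after we replace it by an open subset, with complement of large codimension, of a vector bundle over it. The polynomial is symmetric in the first $k$ marked points, and in the last $r$ together with their variables. Its restriction to $Q_{h,k+r,e}(X)$ is the polynomial of Theorem \ref{main}.

By Corollary \ref{cycledec},
\begin{equation}\label{vanish}
\Theta^r_{h,k,e}=0\qquad\text{for }e>2h-2 .
\end{equation}
We also put $\Theta^0_{h,k,e}=0$ in this range.

\subsection{Factorisation}
Let $S$ be a connected split family. After a finite \'etale cover we can label the connected components $C_v$ of its black and white parts, and the nodes $\nu$ joining them. Let $\LL_\nu$ and $\LL'_\nu$ be the cotangent lines on the black and white branches. Put
$$
\gamma'(S)\ :=\ \boxtimes_v\,\alpha_v,
$$
where $\alpha_v$ is the virtual cycle if $v$ is white, and the pullback of $\Theta$ at $z_\nu=c_1(\LL'_\nu)$ if $v$ is black. By symmetry this descends to $S$. Like $\gamma$, it commutes with Gysin pullback.

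\begin{prop}\label{factor}
For every general split family, $\gamma(S)=\gamma'(S)$.
\end{prop}

\begin{proof}
Put $\delta=\gamma-\gamma'$. We use induction on the black weight $i$, for all $(g,k,d)$ at once. If $i=0$, both cycles are the virtual cycle. If the curve is all black, then $d>2g-2$ and both vanish. Otherwise we may assume that the $C_v$ and the nodes $\nu=1,\dots,r$ are labelled.

For line bundles $M=(M_\nu)$, let $S^M$ be the split family over $S$ obtained by inserting a white bubble of $M_\nu$ at each $\nu$, with $0$ on the black side.

\smallskip\noindent{\em Step 1.} We show that
\begin{equation}\label{euler}
\textstyle\prod_\nu c_1(\LL_\nu^\vee\otimes M_\nu^\vee)\cap\delta(S^M)\ =\ 0 .
\end{equation}
Let $S^+$ be the total space of $\oplus_\nu\LL_\nu^\vee\otimes M_\nu^\vee$, with tautological sections $t_\nu$. Pull each black $C_v$ back to $S^+$, and blow up each attaching section $\nu$ over $\{t_\nu=0\}$. Call the result $C_v^+$. Colour it by the proper transforms of the attaching sections, and glue the white curves to these sections. We get a transverse family over $S^+$. Its black weight is at most $i$, with equality exactly on the zero section, where the family is $S^M$.

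We have glued along white points. So by Proposition \ref{Omega}, $\Omega(S^+)$ is the $\boxtimes$-product of the cycles $\Omega$ of the $C_v^+$ and the virtual cycles of the white curves. Expand the cycle of each $C_v^+$ by \eqref{Adec}. In every term $\gamma=\gamma'$. For the subcurve $C_v$ itself this is the definition of $\Theta$, and for smaller subcurves it is the induction hypothesis.

Now multiply out. A black subcurve of the glued curve is a choice of black subcurve in each $C_v^+$, and the corresponding loci in $S^+$ meet transversely. The virtual cycles of adjacent white pieces multiply to the virtual cycle of their union, by Proposition \ref{Omega}. Hence
$$
\Omega(S^+)\ =\ \textstyle\sum_{a\leq i}\kappa_{a*}\gamma'(S_a^+).
$$
Subtract this from \eqref{Adec} for the glued family. The terms with $a<i$ cancel by induction. So the pushforward of $\delta(S^M)$ along the zero section vanishes. Restricting back to the zero section gives \eqref{euler}.

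\smallskip\noindent{\em Step 2.} We show that $\delta(S^M)=0$. Replace $S$ by $S\times(\PP^a)^r$, and twist $M_\nu$ by the $\nu$-th hyperplane bundle, whose class is $\zeta_\nu$. The resulting cycles $\delta$ are compatible as $a$ varies. For dimension reasons they are the truncations of one polynomial $\delta(\zeta)\in A_*(\cQ_S)[\zeta_1,\dots,\zeta_r]$. By \eqref{euler} it is annihilated by
$$
\textstyle\prod_\nu\big(\zeta_\nu+c_1(\LL_\nu\otimes M_\nu)\big).
$$
Each factor is monic, so $\delta(\zeta)=0$. Its constant term is $\delta(S^M)$.

\smallskip\noindent{\em Step 3.} We remove the bubbles. Over $S\times\mathbb A^1$, blow up the attaching sections of the {\em white} curves over $0$, and glue the black curves to their proper transforms. This is a split family whose space of quasimaps is $\cQ_S\times\mathbb A^1$. At $1$ it is the given family, and at $0$ it is $S^M$ with $M_\nu=\LL'_\nu$. A cycle on $\cQ_S\times\mathbb A^1$ has the same restriction to both fibres. Hence $\delta(S)=\delta(S^M)=0$.
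\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
Let $d>2g-2$. Let $S$ be a finite dimensional approximation of $\fM^{\st}_{g,k,d}$, coloured all black. It is smooth over $\fM$, hence transverse. The union of the $S_i$ parametrises a point of $S$ with a subcurve. It is the disjoint union, over graphs $\Gamma$, of the quotients by $\Aut\Gamma$ of the spaces of curves glued according to $\Gamma$.

Apply \eqref{Adec} and Proposition \ref{factor}, and restrict to the $\varepsilon$-stable locus. A glued quasimap is $\varepsilon$-stable if and only if its pieces are. By Proposition \ref{Omega}(2) we obtain
$$
e^{\refi}(V_{g,k,d})\cap[Q^{\red}_{g,k,d}(\PP^n)]\ =\ \sum_{\text{all }\Gamma}\Gamma(\Theta).
$$
The graph with no black vertex gives $[Q_{g,k,d}(X)]^{\vir}$. With \eqref{vanish}, this proves \eqref{qlp}.

It remains to bound $r$. Let $b=\dim\fM_{h,k+r,e}$. By construction, the coefficients of $\Theta^r_{h,k,e}$ have dimension at least
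$$
b+(n+1)(e+1-h)-\textstyle\sum_i(\ell_ie+1-h)+r .
$$
For a quasimap of degree $e$, the bundle $L$ has a section with finitely many zeros, so $h^0(L)\leq e+1$. Thus $\dim Q_{h,k+r,e}(X)\leq b+(n+1)(e+1)$, and the bound follows. \qed

\begin{coro}\label{inverse}
There are polynomials $\Phi^r_{h,k,e}$, for $r\geq0$ and $e\leq2h-2$, such that for all $g,k,d$,
$$
[Q_{g,k,d}(X)]^{\vir}=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\iota_{\Gamma*}\Delta^!\Big(\prod_{v\ \mathrm{black}}\Phi_v\times\prod_{v\ \mathrm{white}}e^{\refi}(V_v)\cap[Q_v^{\red}(\PP^n)]\Big).
$$
Here $d_v\leq2g_v-2$ at black vertices and $d_v>2g_v-2$ at white ones.
\end{coro}

\begin{proof}
Any symmetric system $\Theta$ of polynomials with $r\geq0$ and $e\leq2h-2$ defines an operator $B_\Theta$ on symmetric collections of cycles $(\alpha_{g,k,d})$. It sums over all graphs, putting $\alpha$ at the white vertices. Substitute one such sum into another, and contract each connected set of black vertices. This shows that $B_\Phi B_\Theta=B_\Psi$, where $\Psi$ is $\Phi+\Theta$ plus terms built from vertices of smaller weight. The inequality $e\leq2h-2$ is preserved by gluing. So we can solve $\Psi=0$ for $\Phi$ by induction on the weight, and then $B_\Phi B_\Theta$ is the identity.

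Take $\Theta$ as in Theorem \ref{main}. Choose its terms with $r=0$ so that $B_\Theta$ sends the virtual cycles to $0$ when $d\leq2g-2$. For $d>2g-2$ it sends them to the reduced cycles. Now apply $B_\Phi$.
\end{proof}

\subsection{A formula for the black vertices}
Fix $r\geq1$. Write $\LL_i$ and $\psi_i$ for the cotangent lines and classes at the last $r$ marked points. Let $\fA$ be the total space of $\oplus_i\LL_i^\vee\otimes M_i^\vee$ over $\fM^{\st}_{h,k+r,e}\times B\GG_m^r$, with tautological sections $t_i$. The curve $C^+$ of Step 1 defines a map $\fA\to\fS$. It is \'etale, since each bubble adds one smoothing parameter and one automorphism.

If $y_i$ is a local coordinate at the $i$-th of these points, removing its proper transform from $C^+$ amounts to adjoining $t_i/y_i$ to $\cO_C$. So on $\fA$,
\begin{equation}\label{Texplicit}
T_j^Z\ =\ R^1\pi_*L^j\,\big/\,\big\langle\text{classes of the polar parts }(t_i/y_i)^a:\ a\geq1,\ 1\leq i\leq r\big\rangle .
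\end{equation}
The restriction of $\Omega$ to $\fA$ is computed on the blowup of the Fitting ideals of \eqref{Texplicit}. By homotopy invariance it gives a polynomial $\Omega^r_{h,k,e}\in A_*(Q_{h,k+r,e}(X))[z_1,\dots,z_r]$. Put
\begin{equation}\label{Xi}
\Xi^r_{h,k,e}\ :=\ \left[\frac{\Omega^r_{h,k,e}}{\prod_i(-z_i-\psi_i)}\right]_+ ,
\end{equation}
where we expand in the $z_i^{-1}$ and keep the monomials with no negative exponent.

\begin{prop}\label{formula}
We have
\begin{equation}\label{closed}
\Theta^r_{h,k,e}\ =\ \sum_\Gamma(-1)^{\#\{\text{white vertices of }\Gamma\}}\ \Gamma(\Xi).
\end{equation}
The sum is over all graphs of type $(h,k+r,e)$ whose last $r$ legs are at black vertices. These legs are treated as edges, with variables $z_1,\dots,z_r$.
\end{prop}

\begin{proof}
Apply \eqref{Adec} and Proposition \ref{factor} to approximations of $\fA$. Subcurves of the black part of $C^+$ are subcurves of $C$, so the terms are indexed by graphs of type $(h,k+r,e)$. If the $(k+i)$-th leg is black, the term lives on $t_i=0$, and the bubble is a white connected component. That leg then acts as an edge with variable $z_i$, and we get a factor $-z_i-\psi_i$. If the leg is white, the bubble does not affect the term, which is independent of $z_i$.

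Hence $\Xi^r_{h,k,e}=\sum_\Gamma\Gamma(\Theta)$, summed over the graphs in the statement. Substitute this into the right side of \eqref{closed}. A graph with $a$ white vertices arises once for each subset of them, with total coefficient $(1-1)^a$. Only the single black vertex survives.
\end{proof}

\subsection{Genus two}\label{genus2}
Let $N=\dim X$ and $P(x)=\sum_ac_{N-a}(T_X)\,x^a$. We use the divided differences
$$
P[x,y]=\frac{P(x)-P(y)}{x-y},\qquad P[x,y,z]=\frac{P[x,y]-P[x,z]}{y-z}.
$$
Let $\cH$ be the Hodge bundle. On $\overline M_{1,1}$ we have $\LL_1=\cH$. On $\overline M_{1,2}$ we have $\LL_1=\LL_2=\cH(D_0)$, where $D_0$ is the divisor on which both points lie on a rational tail. In both cases write $\psi=c_1(\LL_i)$.

\begin{prop}\label{genus1}
On $Q_{1,r,0}(X)=\overline M_{1,r}\times X$ we have
$$
\Theta^1_{1,0,0}=-P[-\psi,z_1],\qquad\Theta^2_{1,0,0}=-P[-\psi,z_1,z_2].
$$
\end{prop}

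\begin{proof}
Only the graph with one vertex occurs in \eqref{closed}, so $\Theta=\Xi$. We work near the divisor $\{\theta=0\}\subset\fA$ where $L$ is fibrewise trivial. Its normal bundle is $\cH^\vee$. The $j$-th power map on the Jacobian is \'etale, so $R\pi_*L^j$ is locally $[\theta:\cO\to\cO]$. On the divisor, $R^1\pi_*L^j=\cH^\vee\otimes L^j$.

The class of $y_i^{-a}$ sends a holomorphic differential to its $(a-1)$-th Taylor coefficient. For $r=2$ all these vanish on $D_0$, and the first vanishes simply. By \eqref{Texplicit}, the Fitting ideal is $(\theta)+I$, where $I=(t_1)$ for $r=1$ and $I=(t_1,t_2)\cdot\cO(-D_0)$ for $r=2$.

Let $E$ be the exceptional divisor. Then $B_j^Z=B_j(-E)$. Since $u\neq0$, the space $\cQ^Z$ lies over the proper transform of $\{\theta=0\}$. This is the blowup $b$ of $I$. It is smooth, with normal bundle $\cH^\vee(-E)$. The truncation of $\cQ^Z$ is cut out over it by $f(u)=0$, so it is smooth. The class of its obstruction bundle is
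$$
\cH^\vee(-E)\otimes\big(\cO(1)^{\oplus n+1}-\oplus_i\cO(\ell_i)-\cO\big)\ =\ \cH^\vee(-E)\otimes T_X .
$$
Thus $\Omega=b_*P(-c_1(\cH)-E)$. For $r=1$ we have $E=-z_1-\psi$, so $\Omega=P(z_1)$. For $r=2$ we have $E=D_0+E'$, where $E'$ is exceptional over $t_1=t_2=0$. The Segre class of this locus gives
$$
\Omega\ =\ b_*P(-\psi-E')\ =\ P(-\psi)-(z_1+\psi)(z_2+\psi)\,P[-\psi,z_1,z_2].
$$
Now use \eqref{Xi}.
\end{proof}

Let $\varepsilon=0+$, $g=2$, $k=0$ and $d\geq3$. There are no rational tails, so the black part is one elliptic tail, two elliptic tails, or an elliptic bridge. Let $z_i$ be the cotangent line classes of the white vertex, and put $[Q'_{0,2,d}(X)]^{\vir}=\Delta^![Q_{0,2,d}(X)]^{\vir}$, supported on $\ev_1=\ev_2$. Omitting the pushforwards, \eqref{qlp} reads
\begin{align}
[Q_{2,0,d}(X)]^{\vir}=\ &e^{\refi}(V_{2,0,d})\cap[Q^{\red}_{2,0,d}(\PP^n)]+P[-\psi,z_1]\cap\big([\overline M_{1,1}]\times[Q_{1,1,d}(X)]^{\vir}\big)\nonumber\\
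&-\tfrac12P[-\psi_1,z_1]\,P[-\psi_2,z_2]\cap\big([\overline M_{1,1}]\times[Q_{0,2,d}(X)]^{\vir}\times[\overline M_{1,1}]\big)\label{g2}\\
&+\tfrac12P[-\psi,z_1,z_2]\cap\big([\overline M_{1,2}]\times[Q'_{0,2,d}(X)]^{\vir}\big).\nonumber
\end{align}
For a Calabi--Yau $3$-fold, $P[-\psi,z]=\psi^2-\psi z+z^2+c_2(T_X)$. For dimension reasons only $-\psi z$ contributes, and the last line vanishes. The correction terms become
\begin{equation}\label{g2CY}
-\frac{z_1}{24}\cap[Q_{1,1,d}(X)]^{\vir}-\frac{z_1z_2}{2\cdot24^2}\cap[Q_{0,2,d}(X)]^{\vir}.
\end{equation}

\begin{rema}
The class $P[-\psi,z]$ is $[K]_{\dim X-1}$ in the notation of \cite{LLO}, so the first line of \eqref{g2} agrees with their Theorem 2. The other two coefficients differ from those printed in the arXiv version. For example, for $X=\PP^2$ the last one is $\frac12$ here and $-\frac12$ there. In that case the locus is a component of the expected dimension, so its multiplicity in the virtual cycle is positive. For a Calabi--Yau $3$-fold, expanding their Theorem 2 also gives \eqref{g2CY}, although their Theorem 1 displays a different last term. Our proofs do not use the results of \cite{LLO}.
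\end{rema}

\subsection{Proof of Theorem \ref{sharp}}
In each case we find a nonempty open substack $W^\circ$ of the moduli space which is smooth of the virtual dimension, and on which $h^1(L)=1$. The virtual cycle restricts to $[W^\circ]\neq0$, while the closure of the locus $R^1\pi_*L=0$ misses $W^\circ$.

\smallskip\noindent(1) Let $W$ be the locus where $C$ is smooth and $L\cong\omega_C$. It is open in a bundle of rank $\chi+g$ over a smooth locus of codimension $g$ in $\fM$. So it is smooth of the virtual dimension. Take a point where $u$ is a basis of $H^0(\omega_C)$. In a first order deformation, the class of $L\otimes\omega^{-1}$ in $H^1(\cO_C)$ pairs to zero with every section that extends. Hence it is zero. So $W$ and the moduli space have the same tangent space, and they coincide near this point. All domains in this neighbourhood are smooth, which proves (1).

\smallskip\noindent(2) Let $W$ be the locus where $C=C_1\cup C_2$ has two smooth components, of genera $h$ and $g-h$, meeting at one point $p$, with $L|_{C_1}\cong\omega_{C_1}$ and all marked points on $C_2$. Since $\deg L|_{C_2}\geq2(g-h)+1$, the bundle $L|_{C_2}$ is very ample and $h^1(L)=1$. So $W$ is open in a bundle of rank $\chi+h+1$ over a smooth locus of codimension $h+1$ in $\fM$. It is again smooth of the virtual dimension.

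Take a point of $W$ without base points, at which $u_1,\dots,u_h$ restrict to a basis of $H^0(\omega_{C_1})$, and $u_0$ vanishes on $C_1$ and has a simple zero at $p$ on $C_2$. Consider a deformation over $\CC[t]/t^2$, with equation $xy=at$ at the node and $x$ the coordinate on $C_2$. On $C_1\smallsetminus p$ we have $u_0=t\eta$ for a regular differential $\eta$. As $x=at/y$, this differential has at most a simple pole at $p$, with residue a nonzero multiple of $a$. The residue theorem gives $a=0$.

The node therefore persists, and the argument of (1) applies to $C_1$. So $W$ coincides with the moduli space near this point. The only graph in \eqref{qlp} whose image meets this neighbourhood has $C_1$ as its black vertex. This proves (2). \qed

\subsection{Calabi--Yau $3$-folds}
We prove Theorem \ref{CY}. Take $k=0$ in \eqref{qlp}. A graph which contributes has at most $g$ black vertices, each of bounded genus, degree and valence. So there are finitely many such graphs once the white degrees are forgotten.

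Fix one of them, with total black degree $e$. Push its polynomials $\Theta_v$ forward by the evaluation maps and use the K\"unneth decomposition. The degree of $\Gamma(\Theta)$ is then a fixed linear combination of products of descendant invariants, with one factor for each white vertex. Summing over the white degrees gives $q^e$ times a polynomial in generating series of genus $<g$. The terms with $d\leq2g-2$, which we must discard, form a polynomial in $q$. This proves the first claim.

For stable maps, consider a descendant invariant of genus $h$ and degree $d>0$. The string equation removes all insertions of $1$. Since $H^1(X)=0$, each remaining insertion has complex degree at least $1$. The virtual dimension equals the number of insertions. So in a nonzero invariant each insertion is a multiple of $\psi$ or of the hyperplane class. By the dilaton and divisor equations, the invariant is $N_{h,d}$ times a fixed polynomial in $d$. Invariants of degree $0$ only add constants. This proves the second claim. \qed

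\end{document}
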